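\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\newtheorem*{prob}{Problem}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\adp}{\mathrm{adp}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{Formality of the HOMFLYPT skein bialgebra in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

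\begin{document}
\maketitle

\begin{abstract}
Alekseev, Kawazumi, Kuno and Naef proved that the Goldman--Turaev Lie bialgebra of a framed surface with boundary is formal, apart from an explicit family of framings in genus one. We prove the corresponding theorem for its quantization: the completed HOMFLYPT skein bialgebra is isomorphic to its associated graded if and only if the framing lies outside that family. The classical theorem is the reduction of this one modulo $h$.

The result extends to the two-parameter quantization. The skein algebra of every compact oriented surface, closed or not, is formal as an algebra, and as a bialgebra once the trivial knot is set to zero. For the excluded framings, we show that the Goldman--Turaev Lie bialgebra has no formality isomorphism at all, whether or not it comes from an expansion of the fundamental group.
\end{abstract}

\section{Introduction}

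\subsection{Goldman--Turaev formality}

Let $\K$ be a field of characteristic zero. Let $\Sigma$ be a compact connected oriented surface of genus $g$ with boundary components $\partial_0\Sigma,\dots,\partial_n\Sigma$, and let $\pi$ be its fundamental group. As in \cite{AKKN}, fix standard generators $\alpha_i,\beta_i,\gamma_j$, so that $\gamma_j$ encircles $\partial_j\Sigma$ and $\prod_i\alpha_i\beta_i\alpha_i^{-1}\beta_i^{-1}\prod_j\gamma_j$ runs along $\partial_0\Sigma$.

A framing $f$ of $\Sigma$ makes the span $|\K\pi|$ of free loops a Lie bialgebra under the Goldman bracket and the Turaev cobracket $\delta^f$. The \emph{adapted} framing has rotation numbers $0$ on $\alpha_i,\beta_i$ and $-1$ on $\gamma_j$. We call $f$ \emph{exceptional} if
\[
g=1,\qquad \rot^f(\gamma_j)=-1\ \text{ for } j=1,\dots,n,\qquad (\rot^f\alpha_1,\rot^f\beta_1)\neq(0,0).
\]

Let $A=\K\langle\langle x_i,y_i,z_j\rangle\rangle$, with $x_i,y_i$ of weight $1$ and $z_j$ of weight $2$, and let $|A|$ be the space of cyclic series. A \emph{group-like expansion} is a homomorphism $\theta$ from $\pi$ to the group-like elements of $A$ such that $\theta(\alpha_i)-1$, $\theta(\beta_i)-1$, $\theta(\gamma_j)-1$ have leading terms $x_i,y_i,z_j$. It identifies the completion of $|\K\pi|$ with its associated graded $|A|$.

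\begin{thm}[\cite{AKKN0,AKKN}]\label{thm:AKKN}
There is a group-like expansion inducing an isomorphism between the completed Goldman--Turaev Lie bialgebra and its associated graded if and only if $f$ is not exceptional.
\end{thm}

Up to conjugation, these expansions are the solutions of the Kashiwara--Vergne (KV) problem of $(\Sigma,f)$ introduced in \cite{AKKN}.

\subsection{The skein bialgebra and its formality problem}

Turaev \cite{Tu} quantized the Lie bialgebra of loops by the HOMFLYPT skein algebra $\Sk$ of links in $\Sigma\times[0,1]$. The product is stacking, and the coproduct $\Delta^f$ is a state sum. The weight filtration extends to $\Sk$, with the deformation parameter $h$ in weight $2$. Write $\widehat\Sk$ for the completion and $\gr\Sk$ for the completed associated graded.

\begin{prob}[Formality problem for skein bialgebras]
Construct a filtered isomorphism of $\K[[h]]$-bialgebras $\widehat\Sk\to\gr\Sk$ that induces the identity on associated graded objects.
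\end{prob}

\subsection{Known results}

Other proofs of classical formality are due to Massuyeau \cite{Ma} and Bar-Natan et al.\ \cite{BN} in genus zero, and to Hain \cite{Ha} and Taniguchi \cite{Ta2} in higher genus. Closed surfaces are treated in \cite{Ta1}.

On the graded side, a quantization of the necklace Lie bialgebra was constructed by Schedler \cite{Sch}; see also \cite{GS}. The coproduct on the full framed skein algebra was constructed by G\'omez Garc\'ia \cite{GG}, by means of parabolic restriction.

The closest work is that of Karuo and Tsuji \cite{KT}, who use two deformation parameters. For surfaces with boundary, they identify a graded quotient of the skein algebra with Schedler's algebra, and they compare the coproducts when the trivial knot is set to zero. In genus zero, they prove formality with respect to the product and the height involution. They list higher genus as work in progress. To our knowledge, formality with respect to the coproduct was open even in genus zero.

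\subsection{Structure of the paper and main results}

Our main result is the following.

\begin{thm}\label{thm:main}
For every $g,n\ge0$ and every framing $f$, the coproduct $\Delta^f$ preserves the weight filtration. The bialgebra $(\Sk,\Delta^f)$ is formal if and only if $f$ is not exceptional. In that case, there is a formality isomorphism whose reduction modulo $h$ is induced by a group-like expansion.
\end{thm}

Reduction modulo $h$ gives back Theorem~\ref{thm:AKKN}, and with it the solvability of the KV problems. Our proof uses neither that theorem nor the divergence cocycle.

In Section~\ref{sec:skein}, we define the skein bialgebra. In Section~\ref{sec:model}, we describe a graded bialgebra $(U,\Delta)$ of invariant differential operators, whose coproduct is a Harish-Chandra projection. In Section~\ref{sec:Z}, we construct an algebra isomorphism $Z\colon\widehat\Sk\to\widehat U$ from a Drinfeld associator, by letting tangles act on the skein module of a handlebody. This action goes back to Alekseev and Schomerus \cite{AS}. The resulting formulas for one strand are those of elliptic associators \cite{CEE,En}, which Humbert \cite{Hu} used for tangles in the thickened torus.

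Section~\ref{sec:coproduct} contains the main new step. We show that $Z$ respects the coproducts for the adapted framing. The two coproducts agree on monotone strands for elementary reasons, and we prove that this forces them to agree on all links.

In Section~\ref{sec:framing}, we change the framing. There we also remove the hypothesis on expansions from the negative half of Theorem~\ref{thm:AKKN}.

\begin{thm}\label{thm:nonformal}
If $f$ is exceptional, there is no isomorphism of filtered Lie bialgebras between the completed Goldman--Turaev Lie bialgebra and its associated graded.
\end{thm}

Section~\ref{sec:ext} gives two extensions. Below, $d$ denotes the value of the trivial knot modulo $h$.

\begin{thm}\label{thm:ext}
\begin{enumerate}
\item[(i)] The skein algebra of any compact connected oriented surface, closed or not, is formal as an algebra. Its quotient by $d$ is formal as a bialgebra.
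\item[(ii)] Theorem~\ref{thm:main} also holds for the two-parameter skein bialgebra of Section~\ref{subsec:bi}.
\end{enumerate}
\end{thm}

\subsection*{Convention}
Skein modules are completed $h$-adically. Tensor products of bialgebras are taken over $\K[[h]]$ and completed. A hat denotes completion by weight. The brackets $\langle x_i,y_i\rangle=1$ denote the intersection pairing, and $\omega=\sum_i[x_i,y_i]+\sum_jz_j$.

\section{The skein bialgebra}\label{sec:skein}

In this section, we recall the skein category and the coproduct, and we extend the coproduct to tangles with two ends.

\subsection{The skein category and its filtration}

Put $R=\K[d][[h]]$, $\zeta=e^{h/2}-e^{-h/2}$ and $v=e^{hd/2}$. Fix a disc $\DD\subset\Sigma$ next to $\partial_0\Sigma$ containing the basepoint. A word $w$ in the signs $\pm$ is placed on a segment of $\DD$, with $+$ marking a downward strand.

The $R$-module $\cS(w,w')$ is spanned by framed oriented tangles in $\Sigma\times[0,1]$ with $w$ at the bottom and $w'$ at the top. The relations are
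\[
L_+-L_-=\zeta L_0,\qquad \text{positive curl}=v,\qquad \text{trivial knot}=(v-v^{-1})/\zeta .
\]
The composite $TT'$ places $T$ above $T'$, and $\Sk=\cS(\emptyset,\emptyset)$.

For $\gamma\in\pi$, let $\gamma^f\in\cS(\pm,\pm)$ be the monotone strand that runs along $\gamma$ as the height decreases, framed by the first vector of $f$. The map $\gamma\mapsto\gamma^f$ is multiplicative. Suppose $D$ is a diagram of this strand, with the vertical framing and the downward orientation. Then
\begin{equation}\label{eq:rot}
\gamma^f=v^{\rot^f D}D,
\end{equation}
where the trivial arc is given rotation number $0$. The sign is fixed by the fact that a descending counterclockwise curl has writhe $-1$. Adding vertical strands near $\partial_0\Sigma$ gives braids $\gamma^f_w\in\cS(w,w)$ in which only the first strand moves.

We use two standard facts.
\begin{enumerate}
\item[(S1)] Every tangle is a composite of tangles in $\DD\times[0,1]$ and of braids $(\gamma_w^f)^{\pm1}$ with $\gamma$ a standard generator. To see this, move all maxima and minima into $\DD\times[0,1]$ and use the usual generators of surface braid groups.
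\item[(S2)] Modulo $h$, a tangle depends only on its homotopy class. Hence $\Sk/h$ is a quotient of $\Sym|\K\pi|$, with the trivial loop $\mathbf1$ mapping to $d$. Also, $\cS(\pm,\pm)$ is topologically spanned by the products $L\gamma^f$, where $L$ is a link placed beside the identity strand.
\end{enumerate}

\begin{dfn}
The \emph{weight filtration} is the smallest filtration $\cS=F^0\supset F^1\supset\cdots$ by $R$-submodules that is compatible with composition and satisfies
\[
h\in F^2,\qquad \gamma_w^f-1\in F^1\ \ (\gamma\in\pi),\qquad (\gamma_j)^f_w-1\in F^2 .
\]
\end{dfn}
It is independent of $f$, since $v\equiv1$ modulo $h$.

\subsection{The coproduct}

A \emph{state} of a link diagram $D$ labels each edge by $1$ or $2$. At each crossing, either both strands keep their labels or the crossing is \emph{cut}. At a cut, the incoming under-edge and the outgoing over-edge have label $1$, and the other two edges have label $2$. Smoothing the cuts and separating the labels gives diagrams $D_1,D_2$. With $\varepsilon_p$ the sign of a crossing, put
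\begin{equation}\label{eq:state}
\Delta^f(D)=\sum_{\text{states}}\ \prod_{p\text{ cut}}(\varepsilon_p\zeta)\ \ v^{\rot^fD_2}D_1\otimes v^{-\rot^fD_1}D_2 ,\qquad
\Delta^f(d)=d\otimes1+1\otimes d .
\end{equation}
This is the state sum of Jaeger \cite{Ja} and Turaev \cite{Tu}; see \cite{GG} for framed surfaces. We take from these works that it respects isotopy and the skein relations and is coassociative. The invariance is a local statement, so it also holds for tangles with prescribed labels at the ends.

Modulo $h$, the operation $h^{-1}[\cdot,\cdot]$ is the Goldman bracket. The states with one cut show that $h^{-1}(\Delta^f-\Delta^{f,\rm op})$ reduces to $\delta^f$.

For $\chi\in H^1(\Sigma;\K)$, let $\partial_\chi$ be the derivation of $\cS$ that multiplies a tangle by the value of $\chi$ on its homology class relative to $\DD$. Formula \eqref{eq:state} gives
\begin{equation}\label{eq:twist}
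\Delta^f=e^{\Omega_\chi}\circ\Delta^{\adp},\qquad
\Omega_\chi=\tfrac h2\,(d\otimes\partial_\chi-\partial_\chi\otimes d),\qquad \chi=\rot^f-\rot^{\adp}.
\end{equation}

Draw tangles in $\cS(\pm,\pm)$ as diagrams with their two ends at nearby points of $\partial_0\Sigma$. Define
\[
\Delta_+^f\colon\cS(+,+)\to\cS(+,+)\otimes\Sk,\qquad \Delta_-^f\colon\cS(-,-)\to\Sk\otimes\cS(-,-)
\]
by \eqref{eq:state}, labelling both ends by $1$ in the first case and by $2$ in the second. On links, both maps agree with $\Delta^f$.

\begin{lem}\label{lem:topweight}
The maps $\Delta^f$ and $\Delta^f_\pm$ are algebra homomorphisms. Moreover, $\Delta_+^f(\gamma^f)=\gamma^f\otimes1$ and $\Delta^f_-(\gamma^f)=1\otimes\gamma^f$.
\end{lem}

\begin{proof}
Consider a state of $TT'$ for $T,T'\in\cS(+,+)$. The label $1$ enters $T$ at the top end and at each cut between $T$ and $T'$. It can leave $T$ only where the two tangles are joined. Hence there is no such cut, and the junction has label $1$. So a state of $TT'$ is a pair of states of $T$ and $T'$, and $\Delta_+^f$ is multiplicative. The same count applies to links.

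Apply this count to the initial segments of a descending diagram $D$. It shows that the constant state is the only one. Thus $\Delta^f_+(D)=D\otimes v^{-\rot^fD}$, and \eqref{eq:rot} gives the value on $\gamma^f$. For $\Delta_-^f$, follow the label $2$ upwards.
\end{proof}

\section{The graded model}\label{sec:model}

In this section, we construct the graded bialgebra that will turn out to be $\gr\Sk$.

\subsection{Invariant differential operators}

For $N\ge1$, let $\cA_N$ be the graded $\K[h]$-algebra generated by \emph{entries} $u_{ab}$, where $u\in\{x_i,y_i,z_j\}$ and $1\le a,b\le N$. The relations are
\[
[(x_i)_{ab},(y_i)_{kl}]=h\,\delta_{al}\delta_{kb},\qquad
[(z_j)_{ab},(z_j)_{kl}]=h\big(\delta_{al}(z_j)_{kb}-\delta_{kb}(z_j)_{al}\big),
\]
and all other pairs of entries commute. This is the tensor product of a Weyl algebra and $n$ homogenized copies of $U(\mathfrak{gl}_N)$. Ordered monomials form a $\K[h]$-basis.

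Let $G=GL_N$ and $V=\K^N$. For a $G$-module $W$, put $u^W=\sum u_{ab}\otimes E_{ab}\in\cA_N\otimes\End W$. For $a\in A$, let $a^W$ be the result of substituting these matrices into $a$. Let $V^w$ be the tensor product of copies of $V$ and $V^*$ prescribed by $w$, and let $u^{(k)}$ denote $u$ acting on the $k$th factor.

\begin{dfn}
The graded category $\cU$ has the same objects as $\cS$. Its morphisms are the families in $\prod_N\cA_N\otimes\Hom(V^w,V^{w'})$ generated by $h$, by $d=(N)_N$, by the $u^{(k)}$, and by the \emph{Brauer morphisms}: permutations, evaluations and coevaluations. Put $U=\cU(\emptyset,\emptyset)$.
\end{dfn}

Thus $U$ is spanned over $\K[h,d]$ by sums of products of entries in which every index occurs once as a row and once as a column. For $n=0$, this is the realization of the quantized necklace algebra by differential operators \cite{Sch,GS}.

A \emph{decorated diagram} is an oriented Brauer diagram with a word in $x_i,y_i,z_j$ on each arc and a cyclic word on each loop. Writing it in some way as a composite of generators gives a \emph{lift} to $\cU$.

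\begin{lem}\label{lem:PBW}
Any choice of one lift for each decorated diagram is a $\K[h]$-basis of $\cU$. In particular, $U/h$ is the symmetric algebra on cyclic words.
\end{lem}

\begin{proof}
Exchanging two entries changes an expression by $h$ times expressions of the same kind and of lower weight. So the lifts span. Modulo $h$, they become products of words and traces in generic matrices. No linear relation among these holds for all $N$ \cite{Pr}. Since $\cA_N$ has no $h$-torsion, the lifts are independent.
\end{proof}

For $\chi\in H^1(\Sigma;\K)$, regard $x_i,y_i,z_j$ as the homology classes of the generators. The formula $\partial_\chi u_{ab}=\chi(u)\delta_{ab}$ defines derivations of $\cA_N$ and $\cU$. We define $\Omega_\chi$ on $U\otimes U$ as in \eqref{eq:twist}.

\subsection{The Harish-Chandra coproduct}

Write $N=m+m'$ and $V=V'\oplus V''$. Give $u_{ab}$ \emph{charge} $+1$ if $a\le m<b$, charge $-1$ if $b\le m<a$, and charge $0$ otherwise. Let $\mathfrak n_\pm$ be the spans of the entries of charge $\pm1$. Each of these spaces is commutative and is normalized by the entries of charge $0$. The basis of ordered monomials gives
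\[
\cA_N=(\cA_m\otimes\cA_{m'})\oplus(\mathfrak n_+\cA_N+\cA_N\mathfrak n_-).
\]
Let $\sP$ be the projection onto the first summand. An element of negative charge lies in $\cA_N\mathfrak n_-$, and an element $b$ of charge zero lies in $\sP(b)+\cA_N\mathfrak n_-$. Hence $\sP$ is multiplicative in charge zero.

\begin{lem}\label{lem:HC}
\begin{enumerate}
\item[(i)] There is a unique graded algebra homomorphism $\Delta\colon U\to U\otimes U$ that specializes to $\sP$ for all $m,m'\ge1$.
\item[(ii)] For $T\in\cU(+,+)$, let $\sP_+(T)$ be $\sP$ applied to the $\End V'$ block of $T$. For $T\in\cU(-,-)$, define $\sP_-(T)$ using the $\End V''^*$ block. Then $\sP_\pm$ are algebra homomorphisms, with $\sP_+(a^V)=a^{V'}$ and $\sP_-(a^{V^*})=a^{V''^*}$ for $a\in A$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Split the range of every index into the two blocks, and move entries of charge $-1$ to the right. Each commutator gives a shorter expression in which every index still occurs once as a row and once as a column, possibly times $m$ or $m'$. Such an expression has charge zero. So the terms surviving $\sP$ contain only entries of charge $0$, and they define an element of $U\otimes U$ independent of $m,m'$.

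(ii) In block notation, $(TT')_{11}=T_{11}T'_{11}+T_{12}T'_{21}$. The entries of $T'_{21}$ have charge $-1$, so $\sP$ kills the second term. On $V^*$, the matrix $u$ is replaced by minus its transpose, and the blocks exchange roles.
\end{proof}

\section{Expansions from associators}\label{sec:Z}

In this section, we construct an isomorphism $Z\colon\widehat\cS\to\widehat\cU$.

\subsection{Action on the skein module of a handlebody}

Fix a Drinfeld associator $\Phi$ over $\K$ \cite{Dr}; its logarithm is a Lie series without linear terms. Put $t=h\sum E_{ab}\otimes E_{ba}$ and $C=\sum E_{ab}E_{ba}$.

Finite-dimensional rational $G$-modules, with morphisms $\Hom_G[[h]]$, form a ribbon category. Its associator is $\Phi(t_{12},t_{23})$, its braiding is the flip composed with $e^{t/2}$, and its twist is $e^{hC/2}$ \cite{Dr,KaT}. The object $V$ satisfies the skein relations with $d=N$.

We normalize left duals so that the coevaluation $\K\to X\otimes X^*$ is the classical one. Then the dual of a morphism is its classical transpose. The value of a tangle in a box is a universal series of chord diagrams, evaluated in $\mathfrak{gl}_N$. On $V^w$, each chord $t_{kl}$ acts as $\pm h$ times a Brauer morphism.

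Let $H$ be a box with $g$ solid arches attached to its top face, their cores lying in the plane of the page. From left to right, the top face contains the feet $1^-,1^+,\dots,g^-,g^+$ of the arches, then $n$ marked points, then $\DD$. Identify $\Sigma$ with the upper boundary of $H$, minus discs around the marked points. The standard generators are as follows, with all connecting paths running in front of the feet and marked points:
\begin{itemize}
\item $\alpha_i$ goes to the left side of $i^-$, follows the outer ridge of the arch, and returns from the right side of $i^+$;
\item $\beta_i$ encircles $i^+$ counterclockwise;
\item $\gamma_j$ encircles the $j$th marked point clockwise.
\end{itemize}
Along these loops, the normal to the page is tangent to $\Sigma$. It defines a framing $f_0$ with rotation numbers $-1,+1,-1$ on $\alpha_i,\beta_i,\gamma_j$. By \eqref{eq:rot},
\begin{equation}\label{eq:f0}
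\alpha_i^{\adp}=v\,\alpha_i^{f_0},\qquad \beta_i^{\adp}=v^{-1}\beta_i^{f_0},\qquad \gamma_j^{\adp}=\gamma_j^{f_0}.
\end{equation}

Choose modules $W_1,\dots,W_n$. Consider the skein module of coloured ribbon graphs in $H$ with one end $X_0$ on the bottom face and ends $W_1,\dots,W_n,V^w$ on the top face. Cutting the arches presents it as a coend \cite{Co,GJS}. Its elements are morphisms
\[
X_0\to(X_1^*\otimes X_1)\otimes\dots\otimes(X_g^*\otimes X_g)\otimes W_1\otimes\dots\otimes W_n\otimes V^w,
\]
with $X_i^*$ joined to $X_i$ through the $i$th arch, modulo sliding morphisms through the arches. By our normalization and the Peter--Weyl theorem, the matrix coefficient maps $\xi\otimes x\mapsto\langle\xi,\mathsf g x\rangle$ identify this module with
\[
\Hom_G(X_0,M\otimes V^w)[[h]],\qquad M=\mathcal O(G)^{\otimes g}\otimes(W_1\otimes\dots\otimes W_n).
\]
Here the two feet of each arch are bracketed together.

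Stack a tangle $T\in\cS(w,w')$ on top of $H$, and extend the strands $W_j$ vertically through the holes. The resulting map is natural in $X_0$. It is therefore given by an element
\[
\rho(T)\in\Hom_G(M\otimes V^w,M\otimes V^{w'})[[h]],
\]
and $\rho$ is a functor.

For $W=V$ or $V^*$, let $l_i$, $r_i$, $t_j$ be the operators $t$ on $M\otimes W$ that couple $W$ to $i^-$, $i^+$, $W_j$, respectively. Let $\mathfrak f$ be the completed Lie algebra they generate. Let $\mathsf g_i^W$ be multiplication by the $\End W$-valued coordinate function of the $i$th copy of $G$.

\begin{lem}\label{lem:rho}
\begin{enumerate}
\item[(i)] A tangle in $\DD\times[0,1]$ acts as the identity of $M$ tensored with its value in the ribbon category.
\item[(ii)] $\rho(\gamma_w^{f})$ is conjugate to $\rho(\gamma^f)\otimes\id$ by $\Phi\big(\sum_i(l_i+r_i)+\sum_jt_j,\ \sum_{k>1}t_{1k}\big)$.
\item[(iii)] $\rho(\beta_i^{f_0})$ and $\rho(\gamma_j^{f_0})$ are conjugate under $\exp\mathfrak f$ to $e^{-r_i}$ and $e^{t_j}$.
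\item[(iv)] $\rho(\alpha_i^{f_0})=B'\,\mathsf g_i^W B$ with $B,B'\in\exp\mathfrak f$, and $\log B+\log B'\equiv\frac12(l_i+r_i)$ modulo brackets.
\end{enumerate}
The Lie series involved do not depend on $N$, $W$ or the $W_j$.
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from the choice of brackets.

Moving $W$ along the top face is a braid in the box. Up to the permutation of factors, it acts by a product of associators and braidings, each involving $W$. In the Drinfeld--Kohno Lie algebra, the ideal generated by the chords ending on $W$ equals the subalgebra they generate. So this product lies in $\exp\mathfrak f$. This proves (iii).

For (iv), read the strand upwards. It first moves to the position $X^*\otimes(X\otimes W)$ at the $i$th arch, then passes over the arch, and finally returns in front of the feet. The first and last steps give $B$ and $B'$. Their crossings cancel in pairs in the linear term, except for one positive crossing with each of $i^-$ and $i^+$.

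In the middle step, push the strand into the arch. The colour of the arch becomes $X'=X\otimes W$. On the left foot, we obtain the morphism $\kappa\colon X^*\to W\otimes X'^*$ determined by
\[
(\id_X\otimes\kappa)\circ\mathrm{coev}_X=\Phi(t_{12},t_{23})\circ\mathrm{coev}_{X'} .
\]
On invariant vectors in a triple tensor product, $t_{12}=\frac h2(C_3-C_1-C_2)$ and $t_{23}=\frac h2(C_1-C_2-C_3)$. These commute, so $\Phi$ acts trivially and $\kappa$ is the classical map. With dual bases $w_k,w^k$ of $W$, the middle step is therefore
\[
\langle\xi,\mathsf gx\rangle\otimes w\longmapsto\sum_k\langle\xi,\mathsf gx\rangle\langle w^k,\mathsf gw\rangle\otimes w_k .
\]
This is $\mathsf g_i^W$.
\end{proof}

\subsection{Exponential coordinates}

Let $\mathcal D$ be the algebra of series $\sum_kh^kD_k$, where $D_k\in\mathrm{Diff}(G^g)\otimes U(\mathfrak{gl}_N)^{\otimes n}$ has order at most $k$. It acts faithfully on the collection of all the modules $M[[h]]$. By (S1) and Lemma~\ref{lem:rho}, every $\rho(T)$ is a uniquely determined matrix over $\mathcal D$.

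Define a homomorphism $\iota\colon\mathcal D\to\widehat\cA_N$ as follows. Expand an operator at the identity in the coordinates $\mathsf g_i=e^{x_i}$, and conjugate it by the square root of the density of Haar measure. Then put $(y_i)_{ab}=-h\,\partial/\partial(x_i)_{ba}$, and put $(z_j)_{ab}=hE_{ba}$ in the $j$th enveloping algebra. The term $h^kD_k$ has image of weight at least $k$, so the series converges.

An invariant vector field $\xi$ preserves Haar measure. Hence $\iota(h\xi)=h(\xi+\frac12\operatorname{div}\xi)$, with the Euclidean divergence. This is the symmetrically ordered operator with the symbol of $h\xi$.

\begin{lem}\label{lem:iota}
We have $\iota(\mathsf g_i^W)=(e^{x_i})^W$, $\iota(t_j)=z_j^W$, and
\[
\iota(l_i)=\Big(\frac{\ad_{x_i}}{1-e^{-\ad_{x_i}}}\,y_i\Big)^W-\frac h2C,\qquad
\iota(r_i)=\Big(\frac{\ad_{x_i}}{1-e^{\ad_{x_i}}}\,y_i\Big)^W-\frac h2C .
\]
\end{lem}

\begin{proof}
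The first two formulas are immediate. Drop the index $i$. An element $E\in\mathfrak{gl}_N$ acts on the right and left feet by the vector fields $\frac{\ad_x}{1-e^{-\ad_x}}E$ and $\frac{\ad_x}{1-e^{\ad_x}}E$. Since $\ad_x$ is skew for the trace form, $l$ and $r$ have the stated Lie series as their symbols. It remains to compare the orderings.

Let $e_a,e^a$ be dual bases of $\mathfrak{gl}_N$, and let $\{\cdot,\cdot\}$ denote the anticommutator. Write $x=\sum x^a\otimes e_a$. Let $Y_k=\sum Y_k^a\otimes e_a$ be the symmetrically ordered operator with symbol $\ad_x^ky$. In $\cA_N\otimes\End W$,
\[
[x,Y_k]=\tfrac12\sum\{x^a,Y_k^b\}\otimes[e_a,e_b]+\tfrac12\sum[x^a,Y_k^b]\otimes\{e_a,e_b\}=Y_{k+1}+c_k,
\]
where $c_k=\frac h2\sum_a\{e_a,\ad_x^ke^a\}$. The tensor $\sum e_a\otimes\ad_x^ke^a$ is $\ad_x$-invariant, and it is skew for odd $k$. Hence $[x,c_k]=0$ for all $k$, and $c_k=0$ for odd $k$.

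It follows that $(\ad_x^ky)^W=Y_k$ for even $k$, while $[x,y]^W=Y_1+hC$. Both series $s/(1-e^{\mp s})$ are the sum of $s/2$ and an even series. This proves the lemma.
\end{proof}

Substitute these formulas into Lemma~\ref{lem:rho}. The central element $C$ acts by $N$ and contributes only through linear terms. We obtain
\[
\iota\rho(\alpha_i^{f_0})=v^{-1}\theta(\alpha_i)^W,\qquad \iota\rho(\beta_i^{f_0})=v\,\theta(\beta_i)^W,\qquad \iota\rho(\gamma_j^{f_0})=\theta(\gamma_j)^W
\]
for group-like series $\theta(\alpha_i),\theta(\beta_i),\theta(\gamma_j)\in A$. Their logarithms have linear terms $x_i,y_i,z_j$, and $\theta(\gamma_j)$ is conjugate to $e^{z_j}$. So $\theta$ is a group-like expansion. The first argument of $\Phi$ in Lemma~\ref{lem:rho}(ii) becomes $\omega^{(1)}-ghd$.

All these formulas are uniform in $N$. Hence the functors $Z_N=\iota\rho$ assemble into a functor $Z\colon\cS\to\widehat\cU$.

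\begin{thm}\label{thm:Z}
The functor $Z$ induces an isomorphism of filtered categories $\widehat\cS\cong\widehat\cU$. It satisfies
\[
Z(\gamma^{\adp})=\theta(\gamma)^W,\qquad Z\circ\partial_\chi=\partial_\chi\circ Z,
\]
and $Z(K)\equiv\tr\theta(K)^V$ modulo $h$ for every knot $K$.
\end{thm}

\begin{proof}
The first formula follows from \eqref{eq:f0}. It implies the congruence, since all associators in Lemma~\ref{lem:rho}(i) and (ii) are $1$ modulo $h$. For the second formula, note that $\partial_\chi$ shifts $u^{V}$ and $u^{V^*}$ by the scalars $\chi(u)$ and $-\chi(u)$. So it kills Lie brackets, and the formula holds on the generators in (S1).

The functor $Z$ is filtered by the definition of the filtration. By (S1), the category $\gr\cS$ is generated over $\K[h,d]$ by tangles in $\DD\times[0,1]$ and by \emph{dots}. A dot on the first strand is the class of $\gamma_w^{\adp}-1$ for a standard generator $\gamma$; dots on other strands are obtained by conjugating with crossings. The functor $\gr Z$ sends these generators to the Brauer morphisms and the $u^{(k)}$.

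We claim that, modulo $h\gr\cS$, they satisfy the defining relations of decorated diagrams. These are:
\begin{itemize}
\item the Brauer relations;
\item a dot commutes with Brauer morphisms on the other strands;
\item a dot slides through a cup or cap with a sign;
\item dots on different strands commute.
\end{itemize}
By (S2), each relation holds in $\cS$ up to terms of higher weight and a term in $h\cS\subset F^2$. This proves the claim for relations of weight at most $2$.

The remaining relations are commutators involving a dot $z_j$, of weight $3$ or $4$. Let $a=(\gamma_j)^{\adp}_w-1$, and let $b$ move the second strand along a generator. The first strand stays in a disc around the $j$th hole, and the second can follow a homotopic loop outside this disc. This gives a braid $b'\equiv b$ modulo $h$ that commutes with $a$. Hence $[a,b-1]=[a,b-b']\in hF^2$, which proves the claim.

By induction on the weight, lifts of decorated diagrams span $\gr\cS$ over $\K[h]$. The functor $\gr Z$ sends them to a basis, by Lemma~\ref{lem:PBW}. So $\gr Z$ is an isomorphism.
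\end{proof}

From now on, we identify $\gr\Sk$ with $\widehat U$ by $\gr Z$. This identification does not depend on $\Phi$; compare \cite{KT}.

\section{Compatibility with the coproduct}\label{sec:coproduct}

The purpose of this section is to prove the following result.

\begin{thm}\label{thm:coproduct}
We have $\Delta\circ Z=(Z\otimes Z)\circ\Delta^{\adp}$.
\end{thm}

Fix $m,m'\ge1$ and put $N=m+m'$. We must show that the algebra homomorphisms
\[
\phi=\sP\circ Z_N,\qquad \psi=(Z_m\otimes Z_{m'})\circ\Delta^{\adp}
\]
from $\Sk$ to $\mathcal E=\widehat\cA_m\otimes\widehat\cA_{m'}$ are equal. The algebra $\mathcal E$ has no $h$-torsion and is $h$-adically separated. Its quotient $\mathcal E/h$ is a power series ring with a Poisson bracket.

\subsection{Antisymmetrizers}

Let $\mathsf e_k$ be the antisymmetrizing idempotent in the Hecke algebra $\mathcal H_k$ over $\K[[h]]$. Let $I_N\subset\Sk$ be the closed span of diagrams containing a box labelled by $\mathsf e_{N+1}$.

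\begin{lem}\label{lem:CH}
Both $\phi$ and $\psi$ vanish on $I_N$.
\end{lem}

\begin{proof}
The box can be moved into $\DD\times[0,1]$. There it acts on $V^{\otimes(N+1)}$ by an idempotent that vanishes modulo $h$, hence by zero. So $Z_N(I_N)=0$, which settles $\phi$.

Inside the box, the state sum is an algebra homomorphism from $\mathcal H_{N+1}$ to a sum of matrix algebras over $\mathcal H_a\otimes\mathcal H_b$, with $a+b=N+1$. Rows and columns are indexed by labellings of the ends.

Divide $\mathcal H_a$ by the ideal generated by $\mathsf e_{m+1}$ if $a>m$, and divide $\mathcal H_b$ by the ideal generated by $\mathsf e_{m'+1}$ if $b>m'$. At least one of these inequalities holds. Modulo $h$, the matrix entries of the image of $\mathsf e_{N+1}$ are multiples of $\mathsf e_a\otimes\mathsf e_b$, so they vanish in the quotient. An idempotent divisible by $h$ in a finite $\K[[h]]$-algebra is zero. Therefore
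\[
\Delta^{\adp}(I_N)\subset I_m\otimes\Sk+\Sk\otimes I_{m'},
\]
and $\psi(I_N)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coproduct}}

We may assume $g\ge1$. Indeed, a surface of genus zero is the part of the genus one surface lying to the right of the arch. By our choice of brackets, $Z$ is compatible with this inclusion, and so are both coproducts.

Put $\phi_\pm=\sP_\pm\circ Z_N$ and $\psi_\pm=(Z_m\otimes Z_{m'})\circ\Delta^{\adp}_\pm$. By Lemmas~\ref{lem:topweight} and~\ref{lem:HC}, these are algebra homomorphisms on $\cS(\pm,\pm)$ extending $\phi$ and $\psi$. Writing $\gamma$ for $\gamma^{\adp}$, we have
\begin{equation}\label{eq:agree}
\phi_+(\gamma)=\theta(\gamma)^{V'}=\psi_+(\gamma),\qquad \phi_-(\gamma)=\theta(\gamma)^{V''^*}=\psi_-(\gamma).
\end{equation}

Modulo $h$, both $\phi$ and $\psi$ send a knot $K$ to $\tr\theta(K)^{V'}+\tr\theta(K)^{V''}$. Suppose that $\phi\equiv\psi$ modulo $h^k$, with $k\ge1$. Then
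\[
E=h^{-k}(\phi-\psi)\bmod h\colon\ \Sk/h\to\mathcal E/h
\]
is a derivation along the common reduction of $\phi$ and $\psi$. We show that $E=0$. By induction on $k$, this proves the theorem.

\medskip
\emph{Step 1: for every knot $K$, the series $E(K)$ is independent of the entries of $x_1$.}
By (S2) and \eqref{eq:agree}, we have $\phi_+\equiv\psi_+$ modulo $h^k$. Let $\gamma\in\pi$, and change the crossings between $K$ and $\gamma$ one at a time. Each smoothing produces a tangle with a single component, which is monotone modulo $h$. Thus
\[
K\gamma-\gamma K=hS+h^2S',\qquad S\in\K\pi,\quad S'\in\cS(+,+).
\]
Apply $\phi_+-\psi_+$. It kills $S$ by \eqref{eq:agree}, so
\[
\big[\phi(K)-\psi(K),\ \theta(\gamma)^{V'}\big]\equiv0\pmod{h^{k+2}}.
\]
Hence $E(K)$ Poisson commutes with all entries of $\theta(\gamma)^{V'}$. Since $\theta(\K\pi)$ is dense in $A$, it commutes with the entries of $y_1^{V'}$. So it is independent of the first block of $x_1$. The maps $\phi_-,\psi_-$ give the same conclusion for the second block.

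\medskip
\emph{Step 2.} Let $\chi$ take the value $1$ on $\alpha_1$ and $0$ on the other generators. Then $E(K)=0$ whenever $\chi(K)\ne0$.

Indeed, $\partial_\chi$ acts on $\mathcal E$ as $\sum_a\partial/\partial(x_1)_{aa}$. The map $\phi$ commutes with $\partial_\chi$ by Theorem~\ref{thm:Z}. So does $\psi$, because the homology classes of $D_1$ and $D_2$ add up to that of $D$. Therefore $\chi(K)E(K)=\partial_\chi E(K)$, which vanishes by Step 1.

\medskip
\emph{Step 3.} Let $K=|\gamma|$ with $\chi(\gamma)=0$. Close the strands of $\mathsf e_{N+1}$ along the loops
\[
a_0=\alpha_1^{-N}\gamma,\qquad a_1=\dots=a_N=\alpha_1 .
\]
This gives an element of $I_N$. By Lemma~\ref{lem:CH}, the derivation $E$ kills its reduction, which is proportional to
\[
\sum_{\sigma\in S_{N+1}}\mathrm{sgn}(\sigma)\prod_{(i_1\cdots i_r)\text{ a cycle of }\sigma}|a_{i_1}\cdots a_{i_r}| .
\]
The class $\chi$ is nonzero on every cycle of length at most $N$. By Step 2, only the $N!$ cycles of length $N+1$ contribute, and each of them gives the loop $K$. Hence $(-1)^NN!\,E(K)=0$.

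So $E$ vanishes on all knots. It also vanishes on $d$, and therefore $E=0$. \qed

\section{Comparison of different framings}\label{sec:framing}

In this section, we prove Theorems~\ref{thm:main} and~\ref{thm:nonformal}.

Put $\Delta_\chi=e^{\Omega_\chi}\circ\Delta$ on $\widehat U$. By \eqref{eq:twist} and Theorems~\ref{thm:Z} and~\ref{thm:coproduct}, every framing $f$ gives an isomorphism
\begin{equation}\label{eq:model}
Z\colon(\widehat\Sk,\Delta^f)\xrightarrow{\ \cong\ }(\widehat U,\Delta_\chi),\qquad \chi=\rot^f-\rot^{\adp}.
\end{equation}
Write $\chi=\chi_1+\chi_2$, where $\chi_1$ vanishes on the $z_j$ and $\chi_2$ vanishes on the $x_i,y_i$. The operators $\Omega_{\chi_1}$ and $\Omega_{\chi_2}$ have weights $1$ and $0$. Hence $\Delta^f$ is filtered, and its associated graded is $\Delta_{\chi_2}$. The framing is exceptional exactly when $g=1$, $\chi_2=0$ and $\chi_1\ne0$.

\subsection{Non-exceptional framings}

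Let $p$ be a linear combination of the $x_i,y_i$, and put $\eta=\langle p,\cdot\rangle$. Then $h^{-1}[\tr p,\cdot]=\partial_\eta$.

\begin{lem}\label{lem:gauge}
Suppose that $a\in U$ has weight $3$, that $\partial_\eta a=0$, and that
\begin{equation}\label{eq:gauge}
\Delta_\chi(a)=a\otimes1+1\otimes a+\tfrac h2(d\otimes\tr p-\tr p\otimes d)+(\text{a central element}).
\end{equation}
Put $\tau=h^{-1}[a,\cdot]$. Then $e^\tau\colon(\widehat U,\Delta_{\chi+\eta})\to(\widehat U,\Delta_\chi)$ is a bialgebra isomorphism, and $\gr e^\tau=\id$.
\end{lem}

\begin{proof}
The derivation $\tau$ has weight $1$ and commutes with $\partial_\eta$. By \eqref{eq:gauge},
\[
\Delta_\chi\circ\tau=(\tau\otimes1+1\otimes\tau+\Omega_\eta)\circ\Delta_\chi .
\]
Exponentiating gives $\Delta_\chi\circ e^\tau=(e^\tau\otimes e^\tau)\circ\Delta_{\chi+\eta}$.
\end{proof}

The elements used below quantize the derivations with which framings are changed in \cite[\S6]{AKKN}.

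\begin{prop}\label{prop:positive}
If $f$ is not exceptional, then $(\Sk,\Delta^f)$ is formal.
\end{prop}

\begin{proof}
By \eqref{eq:model}, it suffices to remove $\chi_1$ using Lemma~\ref{lem:gauge}. If $\chi_1=0$, and in particular if $g=0$, there is nothing to prove.

Let $g\ge2$. It is enough to treat $p\in\K x_k+\K y_k$ for one $k$ at a time. Choose $i\ne k$, put $\mu=[x_i,y_i]^V$, and let
\[
a=\tfrac12\tr(p\mu)-\tfrac h2\,d\tr p .
\]
The projection $\sP$ sends the first diagonal block of $\mu$ to $[x_i,y_i]^{V'}$ and the second to $[x_i,y_i]^{V''}+2hm$. The entries of $p$ commute with those of $\mu$, so off-diagonal blocks do not contribute. This gives \eqref{eq:gauge} for $\chi=0$. Since $\tr\mu=hd^2$, every translation $\partial_\chi$ kills $a$. Moreover, $\Omega_\chi$ sends $d\otimes\tr p$ and $\tr p\otimes d$ to central elements. So \eqref{eq:gauge} holds for all $\chi$.

Let $g=1$ and $\chi(z_j)\ne0$ for some $j$. Put $a=\tr(pz_j)/\chi(z_j)$. Then $a$ is primitive for $\Delta$, and $\partial_\eta a=0$. Also, $\partial_\chi a-\tr p$ is a multiple of the central element $\tr z_j$. Again \eqref{eq:gauge} follows.
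\end{proof}

In both cases, the reduction of $\tau$ modulo $h$ is induced by a derivation of $A$ that sends generators to Lie elements. So the resulting formality isomorphism reduces to one induced by a group-like expansion.

\subsection{Exceptional framings}

\begin{proof}[Proof of Theorem \ref{thm:nonformal}]
Let $\delta_0$ be the cobracket on $|A|$ obtained from $\Delta$; it has weight $-2$. By \eqref{eq:model}, the expansion $\theta$ identifies the completed Goldman--Turaev Lie bialgebra with $|A|$, equipped with the graded bracket and the cobracket $\delta_0+\mathbf1\wedge\partial_\chi$. Here $\partial_\chi$ has weight $-1$.

Suppose that $\Psi$ is a filtered isomorphism from this Lie bialgebra to $(|A|,\delta_0)$. After composing with $(\gr\Psi)^{-1}$, we may assume $\gr\Psi=\id$. The weight one component $\Psi_1$ of $\Psi$ is a derivation of the bracket, and
\begin{equation}\label{eq:obstruction}
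\mathbf1\wedge\partial_\chi=\delta_0\Psi_1-(\Psi_1\otimes1+1\otimes\Psi_1)\,\delta_0 .
\end{equation}

Put $c=|x_1y_1|$. The operator $\ad_c$ multiplies a cyclic word by the number of letters $y_1$ minus the number of letters $x_1$. Since $g=1$, this eigenvalue has the parity of the weight. In particular, $\ad_c$ is invertible in weight $3$. Choose $b$ of weight $3$ with $[b,c]=\Psi_1(c)$. Then $\Psi_1-\ad_b$ commutes with $\ad_c$ and changes the parity of the weight, so it vanishes.

The weight $3$ part of $|A|$ is spanned by the elements $|u^3|$ and $|uz_j|$ with $u\in\K x_1+\K y_1$. The entries of $u$ commute with each other and with those of $z_j$. So $\tr u^3$ and $\tr(uz_j)$ are primitive, and $\delta_0(b)=0$. By the cocycle condition for $\delta_0$, the right side of \eqref{eq:obstruction} is zero.

The left side sends $|u^2|$ to $2\chi(u)\,\mathbf1\wedge|u|$, which is nonzero for some $u$. This is a contradiction.
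\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the negative assertion remains. By Theorem~\ref{thm:Z} and Lemma~\ref{lem:PBW}, the quotient $\widehat\Sk/h$ is the completed symmetric algebra on $|\K\pi|$. A formality isomorphism would restrict, on its primitive elements, to a formality isomorphism of the Goldman--Turaev Lie bialgebra. For exceptional $f$, this contradicts Theorem~\ref{thm:nonformal}.
\end{proof}

\section{Closed surfaces and two parameters}\label{sec:ext}

In this section, we prove Theorem~\ref{thm:ext}.

\subsection{Closed surfaces}

Modulo $d$, we have $v=1$, and rotation numbers disappear from \eqref{eq:state}. The resulting coproduct is defined for every oriented surface. For surfaces with boundary, Theorem~\ref{thm:ext}(i) follows from Theorems~\ref{thm:Z} and~\ref{thm:coproduct}.

Let $n=0$, and let $\overline\Sigma$ be obtained from $\Sigma$ by attaching a disc. Give $\Sk(\overline\Sigma)$ the quotient filtration. For a word $w$ of length $k\ge1$, let $\Gamma_w$ be the braid in which the last strand travels once along $\partial\Sigma$, framed so as to be trivial in $\overline\Sigma\times[0,1]$. By general position, the kernel of $\Sk(\Sigma)\to\Sk(\overline\Sigma)$ is topologically spanned by the elements $T(\Gamma_w-1)T'$.

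Up to framing, $\Gamma_w$ is a full twist of the last strand around all feet and all other strands. Hence $Z(\Gamma_w)$ is conjugate to $e^{\mu_w}$, where
\[
\mu_w=\omega^{(k)}+\sum_{l<k}t_{lk}+c\,hd
\]
for a constant $c$. The element $\mu_w$ is homogeneous of weight $2$, and $e^{\mu_w}-1$ equals $\mu_w$ times a unit. As $Z$ is an isomorphism of categories, it sends the closure of the kernel to the closed span of the elements $T\mu_wT'$. This is a homogeneous ideal of $\widehat U$.

So $Z$ descends to a formality isomorphism for the algebra $\Sk(\overline\Sigma)$. Modulo $d$, the quotient map from $\Sk(\Sigma)$ respects the coproducts, and hence so does the induced isomorphism. \qed

\subsection{Two parameters}\label{subsec:bi}

Adjoin an invertible scalar $s$ of weight $0$, and put $h_1=sh$ and $h_2=s^{-1}h$. Write $\#L$ for the number of components of a link. Let $\Sk^{\rm bi}$ be the closed $\K[h_1,h_2,sd]$-span of the elements $s^{\#L}L$ in the completion of $\widehat\Sk[s^{\pm1}]$, with the induced filtration.

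Up to the unit $\zeta/h\in\K[[h_1h_2]]$, these elements satisfy the skein relation with coefficient $h_1$ at crossings of different components and $h_2$ at self-crossings. Thus $\Sk^{\rm bi}$ is the completed framed form of Turaev's biquantization \cite{Tu}.

Similarly, let $U^{\rm bi}$ be the $\K[h_1,h_2]$-span of the elements $s^{r}a$, where $a\in U$ is a lift of a decorated diagram with $r$ loops. Each factor $d$ counts as a loop.

\begin{proof}[Proof of Theorem \ref{thm:ext}(ii)]
In the relations of $\cA_N$, in the chords $t_{kl}$, and in the scalar $hd$, each factor $h$ comes with a reconnection that changes the number of loops by $\pm1$. After rescaling by $s$, it therefore becomes $h_1$ or $h_2$.

It follows that $U^{\rm bi}$ is a graded algebra, free over $\K[h_1,h_2]$ on the rescaled basis of Lemma~\ref{lem:PBW}. It also follows that every $\Delta_\chi$ restricts to $\widehat U^{\rm bi}$, and that $Z(\Sk^{\rm bi})\subset\widehat U^{\rm bi}$. Modulo $(h_1,h_2)$, the map $Z$ is induced by $\theta$, so it has dense image. Hence $Z(\Sk^{\rm bi})=\widehat U^{\rm bi}$.

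For the elements $a$ of Proposition~\ref{prop:positive}, we have $sa\in U^{\rm bi}$ and $\tau=h_1^{-1}[sa,\cdot]$. Every term of a commutator joins two different loops, and so is divisible by $h_1$. Thus $e^{\pm\tau}$ preserves $\widehat U^{\rm bi}$, and formality follows for non-exceptional framings. Conversely, setting $h_1=h_2$ recovers $\widehat\Sk$, so formality fails for exceptional framings.
\end{proof}

\begin{rem}
The classical limits of our isomorphisms give solutions of the KV problems. We do not know whether every solution of a KV problem lifts to a formality isomorphism of the skein bialgebra.
\end{rem}

\end{document}
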